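# Approximation Algorithms for Clustering with Arbitrary Norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every monotone norm $f$, approximating $k$-clustering with objective $f$ is no harder in general metrics than on stars, up to an absolute constant factor. In this problem, we choose $k$ centers so as to minimize the $f$-norm of the vector of distances from the clients to the centers. The norm need not be symmetric, so the problem includes socially fair clustering and clustering with cascaded norms. On a star, it asks for a given number of disjoint blocks of coordinates of minimum total norm. We show that any $\alpha$-approximation for this selection problem, even one that returns only half of the requested blocks, yields an $O(\alpha)$-approximation in all metrics.

As consequences, we obtain an $e^{O(p)}\frac{\log\ell}{\log\log\ell}$-approximation for every monotone symmetric norm of the $\ell_p$-costs of $\ell$ groups, an $O(q/\log q)$-approximation for $q$-supermodular norms, and an $O(\sqrt{k/\log k})$-approximation for submodular norms. These bounds have matching lower bounds, for fixed $p$ in the first case. For arbitrary norms, we obtain an $O(\alpha)$-approximation in time $\exp(O(k\log\alpha/\alpha^2))\cdot\mathrm{poly}$. This exponent is optimal in the oracle model up to the factor $\log\alpha$.

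## 1 Introduction

A clustering that is cheap on average may serve some people poorly. One remedy is to change the objective. In socially fair clustering (M. Abbasi et al., 2021; Ghadiri et al., 2021), the clients form $\ell$ groups, described by weights $w_1,\dots,w_\ell\ge0$. The cost of group $j$ is
$$\operatorname{cost}(C,w_j)=\sum_u w_j(u)\,d(u,C)^p,$$
and we minimize the largest of these costs. Other notions of fairness average over the worst-off groups, weight the groups by rank, or give priorities to individuals. After taking a $p$-th root where needed, each of these objectives is a monotone norm of the vector of distances. We study all such objectives together.

**Definition 1 (Norm Clustering).** We are given a metric space with distance $d$, a set $P$ of $n$ clients located at its points, a set $F$ of candidate centers, and an integer $k\geq1$. We are also given a norm $f$ on $\mathbb R^P$ that is *monotone*: $f(x)\le f(x')$ whenever $0\le x\le x'$. For nonempty $C\subseteq F$, let $d_C$ be the vector with coordinates $d_C(u)=d(u,C)$. In $f$-clustering, we minimize $f(d_C)$ subject to $|C|\le k$.

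Chakrabarty and Swamy (2019) gave a constant-factor approximation for all *symmetric* monotone norms. Without symmetry, progress has been made one family of norms at a time. For socially fair clustering, Anthony et al. (2010) gave an $O(\log n+\log\ell)$-approximation when $p=1$. Makarychev and Vakilian (2021) obtained the factor $e^{O(p)}\frac{\log\ell}{\log\log\ell}$. Bhattacharya et al. (2014) showed that $\Omega(\frac{\log \ell}{\log\log\ell})$ is necessary unless $\mathrm{NP}\subseteq\bigcap_{\delta>0}\mathrm{DTIME}(2^{n^\delta})$.

Chlamtáč et al. (2022) considered the $\ell_q$-norm of the $\ell_p$-norms of the groups. They obtained the factors $O((q/\ln(1+q/p))^{1/p})$ for $p\le q$ and $O(k^{(p-q)/(2pq)})$ for $p\ge q$, using a different relaxation in each regime.

Thus, the answer ranges from a constant to a power of $k$, depending on the norm. It is natural to ask what determines it.

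**Our Results.** We show that it is determined by the following problem, which involves no metric.

**Definition 2 (Selection).** We are given $m$ items and an integer $1\le s\le m$. Item $v$ is a vector $a_v=\delta_v\mathbf 1_{Q_v}$, where $\delta_v>0$ and the blocks $Q_v\subseteq P$ are nonempty and pairwise disjoint. Write $a(T)=\sum_{v\in T}a_v$ and $\mathrm{opt}=\min_{|T|=s}f(a(T))$. For $\alpha\ge1$, an *$\alpha$-selector* for $f$ is an algorithm that returns a set $T$ with
$$|T|\ge s/2\qquad\text{and}\qquad f(a(T))\le\alpha\cdot\mathrm{opt}.$$

Selection is clustering on a star. Put the clients of $Q_v$ at a leaf at distance $\delta_v$ from an open hub, and let $T$ be the set of leaves that get no center.

**Theorem 3.** *Let $f$ be any monotone norm.*

*(a) Given an $\alpha$-selector for $f$, one can compute an $O(\alpha)$-approximation for $f$-clustering in every metric. The algorithm is deterministic and takes polynomial time, apart from polynomially many calls to the selector, each with at most $2k$ items.*

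*(b) An $\alpha$-approximation algorithm for $f$-clustering on star metrics gives an $(\alpha+1)$-selector for $f$ that always returns at least $s$ items.*

*The constant in (a) is absolute.*

So for each individual norm, three problems have the same approximability up to a constant factor: clustering in general metrics, selecting $s$ items, and selecting $s/2$ items. Both reductions keep the norm unchanged. To our knowledge, no such equivalence was known.

To approximate a new clustering objective, it is now enough to design a selector. Our first application extends the guarantee of Makarychev and Vakilian from the maximum to every norm that treats the groups alike.

**Theorem 4.** *For every $p\ge1$ and every monotone symmetric norm $h$ on $\mathbb R^\ell$, there is a randomized polynomial-time $e^{O(p)}\frac{\log\ell}{\log\log\ell}$-approximation for minimizing $h(\operatorname{cost}(C,w_1),\dots,\operatorname{cost}(C,w_\ell))$.*

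Following Kesselheim et al. (2024), call $f$ *$q$-supermodular* if
$$f(x+x'+x'')^q-f(x+x')^q\ge f(x+x'')^q-f(x)^q\qquad\text{for all }x,x',x''\ge0.$$
Following Patton et al. (2023), call $f$ *submodular* if $f(x\vee x')+f(x\wedge x')\le f(x)+f(x')$ for all $x,x'\ge0$.

**Theorem 5.** *For $q\ge2$, there is a deterministic polynomial-time $O(q/\log q)$-approximation for clustering with any $q$-supermodular norm.*

The hardness result of Bhattacharya et al. matches both theorems. For Theorem 4, take $h$ to be the maximum. For Theorem 5, take $q=\lceil\log_2\ell\rceil$. The $\ell_q$-norm of the group costs with $p=1$ is then $q$-supermodular and within a factor of 2 of their maximum.

**Theorem 6.**

*(a) For submodular norms, there is a randomized polynomial-time $O(\sqrt{k/\log k})$-approximation.*

*(b) For every monotone norm and every $2\le\alpha\le\sqrt k$, there is an $O(\alpha)$-approximation that runs in time $\exp(O(k\log\alpha/\alpha^2))\cdot\mathrm{poly}$. In particular, there is a polynomial-time $O(\sqrt k)$-approximation.*

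*(c) For integers $\alpha\ge2$ and $k\ge22\alpha^2$, every randomized $\alpha$-approximation algorithm needs at least $(2^{\lfloor k/(22\alpha^2)\rfloor-1}-1)/(2k)$ queries to the norm. This holds even for submodular norms on uniform metrics with $n\le2k$. In particular, (a) is optimal.*

For arbitrary norms in polynomial time, a gap of $\sqrt{\log k}$ remains between (b) and (c).

Our proof of Theorem 3 starts with the filtering of Lin and Vitter (1992) and the consolidation of Charikar et al. (2002). These reduce the instance to $k+t$ well-separated locations, of which $t$ must be closed. We cannot close a location together with its nearest neighbor, so we need $2t$ cheap locations to choose from. The optimal solution guarantees only $t$. Closing what we can and repeating would take $\Theta(\log t)$ rounds, each with its own loss.

We instead call the selector at most eight times, each time removing the items it returns. Either we collect $2t$ cheap locations, or the failure of the selector yields a valid inequality that the fractional solution violates. We then continue with the ellipsoid method.

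The closest earlier argument is that of Chlamtáč et al. (2022). They combine consolidation with round-or-cut (Carr et al., 2000), using explicit moment constraints designed for cascaded norms. Chakrabarty and Negahbani (2019) derive cuts from an auxiliary problem for variants of $k$-center. The new ingredient here is the peeling argument of Lemma 15, which works with an arbitrary approximate selector and an arbitrary norm.

**Related Work.** Clustering with arbitrary monotone norms has mostly been studied in the parameterized setting. F. Abbasi et al. (2023) gave approximation schemes parameterized by $k$ for structured metrics. Dai et al. (2025) gave a $(3+\varepsilon)$-approximation parameterized by $k$ and $\varepsilon$ for general metrics. Ghadiri et al. (2022) gave constant-factor approximations for socially fair clustering with a fixed number of groups. Selection for submodular functions was studied by Svitkina and Fleischer (2011), whose algorithm and hard functions we use in Theorem 6.

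## 2 Preliminaries

Let $z^*$ be the optimal clustering cost. For a client $u$, define the closed and open balls of candidates
$$\mathcal B(u,r)=\{i\in F:d(u,i)\le r\},\qquad \mathcal B^\circ(u,r)=\{i\in F:d(u,i)<r\}.$$
For $y\in\mathbb R^F$ and $B\subseteq F$, write $y(B)=\sum_{i\in B}y_i$. A set of centers $C$ *misses* $B$ if $C\cap B=\emptyset$.

A vector $g\ge0$ is a *dual vector* if $\langle g,x\rangle\le f(x)$ for all $x\ge0$. We access norms through a first-order oracle. Given $x\ge0$, it returns $f(x)$ and a dual vector $g$ with $\langle g,x\rangle=f(x)$. The positive part of any subgradient at $x$ is such a vector.

All input numbers and oracle answers have polynomial bit length. We write the proofs for exact answers; a relative error of $1/(10n)$ changes only the constants. We also allow randomized selectors that succeed with constant probability. Repeating such a selector, and keeping its cheapest output of size at least $s/2$, makes its failure probability exponentially small.

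For $x\ge0$, let $\operatorname{Top}_r(x)$ be the sum of the $r$ largest coordinates of $x$. We need three standard facts.

**Claim 7 (Chernoff bounds).** *Let $Y$ be a sum of independent random variables with values in $[0,b]$, and let $\mathbf E[Y]\le\mu$. For $\Lambda\ge e$, we have $\Pr[Y\ge\Lambda(\mu+b)]\le(e/\Lambda)^\Lambda$. If $b=1$, then also $\Pr[Y<\mathbf E[Y]/2]\le e^{-\mathbf E[Y]/8}$.*

**Claim 8 (Ky Fan dominance; see Chakrabarty and Swamy, 2019).** *If $x,x'\ge0$ and $\operatorname{Top}_r(x)\le\operatorname{Top}_r(x')$ for all $r$, then $h(x)\le h(x')$ for every monotone symmetric norm $h$.*

**Theorem 9 (Ellipsoid method; Grötschel et al., 1988).** *Let $K\subseteq[0,2]^N$ be a convex body of volume at least $\varepsilon$. Suppose that a procedure, given a rational point $y$, either accepts $y$ or returns a linear inequality that holds on $K$ and is violated by $y$. Then one can find an accepted point in oracle-polynomial time, using $\mathrm{poly}(N,\log(1/\varepsilon))$ calls.*

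## 3 LP Relaxation for Norm Clustering

Fix a guess $z>0$ for the optimal cost. Our relaxation has one variable $y_i$ for each candidate $i\in F$, and three families of constraints.

**LP Relaxation: $\mathrm{NormLP}(z)$**

$$0\le y_i\le2\quad\text{for all }i\in F,\qquad 1\le y(F)\le k+\tfrac14, \tag{1}$$

$$\sum_{u\in P}g_u\,r_u\,\bigl(1-y(\mathcal B^\circ(u,r_u))\bigr)\le z, \tag{2}$$

$$\sum_{v\in U}\bigl(1-y(B_v)\bigr)\le s-1. \tag{3}$$

Constraint (2) is present for every dual vector $g$ and all radii $r_u\ge0$. Constraint (3) is present for every family $\{B_v\}_{v\in U}$ of subsets of $F$ and every integer $s$ such that each solution of cost at most $z$ misses fewer than $s$ of the sets $B_v$.

We never need to recognize all constraints of type (3). We use only those that the selector certifies. The slack in (1) serves to give the feasible region positive volume.

**Claim 10.** *If $z\ge z^*$, then the feasible region of $\mathrm{NormLP}(z)$ contains a cube of side $1/(4|F|)$.*

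*Proof.* Let $y^*$ be the indicator vector of an optimal solution $C^*$. For every $u$ and $r_u$,
$$r_u\bigl(1-y^*(\mathcal B^\circ(u,r_u))\bigr)\le d(u,C^*).$$
Indeed, the left side is nonpositive if $C^*$ meets the ball. Otherwise it equals $r_u\le d(u,C^*)$. Hence the left side of (2) at $y^*$ is at most $\langle g,d_{C^*}\rangle\le z^*\le z$.

The left side of (3) at $y^*$ is at most the number of sets missed by $C^*$, so (3) holds too.

Increasing $y$ preserves (2) and (3). Therefore, every point of $y^*+[0,1/(4|F|)]^F$ satisfies (1)–(3). ∎

**Outline of Our Algorithm.** We describe a procedure that receives a point $y$ satisfying (1). It either finds a violated constraint or outputs at most $k$ centers of cost $O(\alpha z)$. Step 1 builds a selection instance from $y$. Step 2 runs the selector on that instance. Appendix A explains why we may assume that $z\in[z^*,2z^*]$.

## 4 Step 1: Constructing a Selection Instance

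### 4.1 Overview

We group the clients into blocks around well-separated representatives, and each block becomes an item. We then show that every good clustering gives a cheap set of items, and that every sufficiently large cheap set of items gives a good clustering.

### 4.2 Consolidating Locations

Define the fractional radius of a client $u$ by
$$\mathcal R(u)=\min\{r\ge0:\ y(\mathcal B(u,r))\ge3/4\}.$$
It is finite because $y(F)\ge1$. We view $\mathcal R$ as a vector in $\mathbb R^P$.

**Claim 11.** *If $f(\mathcal R)>4z$, then we can find a violated constraint of type (2) in polynomial time.*

*Proof.* Take $r_u=\mathcal R(u)$ and a dual vector $g$ with $\langle g,\mathcal R\rangle=f(\mathcal R)$. By the minimality of $\mathcal R(u)$, we have $y(\mathcal B^\circ(u,r_u))<3/4$. So the left side of (2) is at least $f(\mathcal R)/4>z$. ∎

From now on, assume that
$$f(\mathcal R)\le4z. \tag{4}$$

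Start with $P'=\emptyset$ and scan the clients in nondecreasing order of $\mathcal R$. If the current client $u$ is within distance $2\mathcal R(u)$ of some $v\in P'$, choose one such $v$ and set $\pi(u)=v$. Otherwise, add $u$ to $P'$ and set $\pi(u)=u$. By construction,
$$d(u,\pi(u))\le2\mathcal R(u),\qquad \mathcal R(\pi(u))\le\mathcal R(u)\qquad\text{for all }u\in P, \tag{5}$$
$$d(v,v')>2\max(\mathcal R(v),\mathcal R(v'))\qquad\text{for all distinct }v,v'\in P'. \tag{6}$$

For $v\in P'$, let $c(v)$ be a candidate nearest to $v$. The ball $\mathcal B(v,\mathcal R(v))$ is nonempty, so $d(v,c(v))\le\mathcal R(v)$.

If $|P'|\le k$, we output $C=\{c(v):v\in P'\}$. By (5), we have $d_C\le3\mathcal R$, and so the cost is at most $12z$. We may thus assume that
$$m:=|P'|=k+t,\qquad t\ge1.$$

For $v\in P'$, define
$$\delta_v=\min_{v'\in P'\setminus\{v\}}d(v,v'),\qquad Q_v=\pi^{-1}(v),\qquad a_v=\delta_v\mathbf 1_{Q_v},\qquad B_v=\mathcal B^\circ(v,\delta_v/2).$$
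The vectors $a_v$ are the items of our selection instance.

**Claim 12.** *The balls $B_v$ are pairwise disjoint, $y(B_v)\ge3/4$ for every $v\in P'$, and $m\le2k$.*

*Proof.* A common point of $B_v$ and $B_{v'}$ would give $d(v,v')<\delta_v/2+\delta_{v'}/2\le d(v,v')$, which is impossible. By (6), we have $\mathcal R(v)<\delta_v/2$. Thus $B_v$ contains $\mathcal B(v,\mathcal R(v))$, and $y(B_v)\ge3/4$. Summing over $v$ gives $3m/4\le k+1/4$, and hence $m\le2k$. ∎

### 4.3 Relating the Costs of Clustering and Selection

**Lemma 13.** *Let $C$ be a solution of cost at most $z$, and let $T_C=\{v\in P':C\text{ misses }B_v\}$. Then $f(a(T_C))\le18z$.*

*Proof.* Let $v\in T_C$ and $u\in Q_v$. By (5),
$$\delta_v/2\le d(v,C)\le2\mathcal R(u)+d(u,C).$$
The blocks are disjoint, so $a(T_C)\le4\mathcal R+2d_C$ coordinatewise. Now apply monotonicity, the triangle inequality for $f$, and (4). ∎

**Lemma 14.** *Given $D\subseteq P'$ with $|D|\ge2t$, we can find in polynomial time a set $C$ of at most $k$ centers with*
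$$f(d_C)\le12z+\tfrac32 f(a(D)).$$

*Proof.* Order the pairs of points of $P'$ by distance, breaking ties arbitrarily. Let $\{v,\nu(v)\}$ be the first pair that contains $v$, so that $d(v,\nu(v))=\delta_v$. These pairs form a forest. Indeed, the last edge of a cycle could not be the first pair for either of its endpoints.

Properly color the forest with two colors, and let $T$ be the larger color class within $D$. Then $|T|\ge t$, and $\nu(v)\notin T$ for every $v\in T$. Output
$$C=\{c(v):v\in P'\setminus T\}.$$
This set is nonempty, and $|C|\le m-t=k$.

Consider a client $u\in Q_v$. If $v\notin T$, then (5) gives
$$d(u,C)\le2\mathcal R(u)+\mathcal R(v)\le3\mathcal R(u).$$
If $v\in T$, then $c(\nu(v))\in C$, and $\mathcal R(\nu(v))<\delta_v/2$ by (6). Hence
$$d(u,C)\le2\mathcal R(u)+\delta_v+\mathcal R(\nu(v))\le2\mathcal R(u)+\tfrac32\delta_v.$$
Thus $d_C\le3\mathcal R+\frac32a(D)$, and the lemma follows from (4). ∎

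## 5 Step 2: Rounding with a Selector

It remains to find a cheap set of $2t$ items. Such a set need not exist. The next lemma shows that whenever we fail to find one, we can cut off $y$.

**Lemma 15.** *Using at most eight calls to an $\alpha$-selector, we can find either a set $D\subseteq P'$ with $|D|\ge2t$ and $f(a(D))\le144\alpha z$, or a constraint of type (3) violated by $y$.*

*Proof.* Let $s=\lceil t/2\rceil$ and start with $D=\emptyset$. While $|D|<2t$, perform the following round.

1. Let $U=P'\setminus D$. If $|U|<s$, the round fails.
2. Run the selector on the items of $U$ with target $s$, and let $T$ be its output. If $f(a(T))>18\alpha z$, the round fails.
3. Otherwise, add $T$ to $D$.

We stop at the first failure. Every successful round adds at least $s/2\ge t/4$ new items, so there are at most eight rounds. If none fails, then $|D|\ge2t$, and the triangle inequality gives $f(a(D))\le8\cdot18\alpha z$.

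Suppose that a round fails. We claim that
$$\sum_{v\in U}(1-y(B_v))\le s-1 \tag{7}$$
is a constraint of $\mathrm{NormLP}(z)$. Assume instead that a solution of cost at most $z$ misses at least $s$ of the balls $B_v$ with $v\in U$. Then $|U|\ge s$. By Lemma 13 and monotonicity, some $s$ items of $U$ have total norm at most $18z$. The selector would therefore have returned a set of norm at most $18\alpha z$, and the round would not have failed.

Now we show that $y$ violates (7). By Claim 12 and (1),
$$\sum_{v\in P'}(1-y(B_v))\ge m-y(F)\ge t-\tfrac14.$$
Each term of this sum is at most $1/4$. Since $|D|<2t$, the terms with $v\in D$ add up to less than $t/2$. Consequently,
$$\sum_{v\in U}(1-y(B_v))>\frac t2-\frac14>\frac{t-1}{2}\ge s-1.\qquad∎$$

**Algorithm 1: rounding or separating a point $y$.**

1. If $y$ violates (1), return the violated inequality.
2. Compute $\mathcal R$. If $f(\mathcal R)>4z$, return the constraint from Claim 11.
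3. Compute $P'$. If $|P'|\le k$, accept and output $\{c(v):v\in P'\}$.
4. Apply Lemma 15. If it finds a violated constraint, return that constraint.
5. Otherwise, accept and output the centers that Lemma 14 constructs from $D$.

**Proof of Theorem 3.** (a) Let $z\in[z^*,2z^*]$. Every inequality returned by Algorithm 1 belongs to $\mathrm{NormLP}(z)$, and so it holds on the cube from Claim 10. This cube has volume $(4|F|)^{-|F|}$. By Theorem 9, we reach an accepted point after polynomially many runs of Algorithm 1.

The output has at most $k$ centers. By Lemmas 14 and 15, its cost is at most
$$12z+\tfrac32\cdot144\alpha z\le228\alpha z\le456\,\alpha z^*.$$
By Claim 12, every call to the selector has at most $2k$ items.

(b) Given a selection instance, build a star with a leaf at distance $\delta_v$ from the hub for each item $v$. Place the clients of $Q_v$ at leaf $v$, and all remaining clients at the hub. Every vertex is a candidate, and $k=m-s+1$.

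Let $T^*$ be an optimal selection. Opening the hub and the leaves outside $T^*$ costs $\mathrm{opt}$. So the clustering algorithm returns a set $C$ of cost at most $\alpha\cdot\mathrm{opt}$.

Let $T$ be the set of leaves outside $C$. Then $|T|\ge s-1$ and $a(T)\le d_C$. If $|T|=s-1$, add the item of smallest norm outside $T$. Its norm is at most $\mathrm{opt}$, since $T^*\setminus T\ne\emptyset$. ∎

## 6 Selectors for Specific Norms

We now prove Theorems 4 and 5 and the upper bounds in Theorem 6.

### 6.1 Symmetric Norms of the Group Costs

Choose $\Lambda\ge e$ so that
$$(\ell+1)(\log_2\ell+1)(e/\Lambda)^\Lambda\le1/100.$$
We can take $\Lambda=O(\log\ell/\log\log\ell)$, where this expression is read as a constant for small $\ell$. The thresholds in the next proof follow the approach of Chakrabarty and Swamy (2019).

**Lemma 16.** *Let $A_1,\dots,A_m\in\mathbb R^\ell_{\ge0}$, let $1\le s\le m$, and let $h$ be a monotone symmetric norm. Write $A(T)=\sum_{v\in T}A_v$. In polynomial time and with probability at least $1/10$, we can find a set $T$ with $|T|\ge s/2$ and*
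$$h(A(T))\le16\Lambda\min_{|T^*|=s}h(A(T^*)).$$

*Proof.* If $s$ of the vectors are zero, return them. Otherwise, let $T^*$ be optimal and put $L^*=A(T^*)\neq0$. Below, $r$ ranges over the powers of two between $1$ and $\ell$. Let $\theta_r$ be the smallest integer power of two that is at least $\operatorname{Top}_r(L^*)/r$.

We can enumerate the sequence $(\theta_r)$. The value $\theta_1$ lies between some positive entry $A_{vj}$ and $2sA_{vj}$, so it has polynomially many possible values. The sequence is nonincreasing and stays above $\theta_1/(2\ell)$. Given $\theta_1$, this leaves $O(\ell^2)$ possibilities. We run the procedure below for every guess and return the cheapest set of size at least $s/2$. It suffices to analyze the correct guess.

Let $b_{vr}=\sum_j(A_{vj}-\theta_r)^+$. Find $x\in[0,1]^m$ with $\sum_vx_v=s$ such that the vector $L=\sum_vx_vA_v$ satisfies, for every $r$,
$$\operatorname{Top}_r(L)\le r\theta_r,\qquad\sum_vx_vb_{vr}\le r\theta_r,\qquad x_v=0\ \text{ whenever } b_{vr}>r\theta_r.$$
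This can be written as a linear program. The indicator vector of $T^*$ satisfies the first constraint by the definition of $\theta_r$. It satisfies the other two because
$$\sum_{v\in T^*}b_{vr}\le\sum_j(L^*_j-\theta_r)^+\le\operatorname{Top}_r(L^*)\le r\theta_r.$$
Here the middle inequality holds since $\theta_r$ is at least the $r$-th largest coordinate of $L^*$.

Include each $v$ in $T$ independently with probability $x_v$. By Claim 7 and a union bound, with probability at least $99/100$ we have, for all $r$ and $j$,
$$\sum_{v\in T}\min(A_{vj},\theta_r)\le\Lambda(L_j+\theta_r),\qquad\sum_{v\in T}b_{vr}\le2\Lambda r\theta_r.$$
Also, $\Pr[|T|<s/2]\le e^{-1/8}<0.89$. So with probability at least $1/10$, these inequalities hold and $|T|\ge s/2$. In that case,
$$\operatorname{Top}_r(A(T))\le\Lambda\bigl(\operatorname{Top}_r(L)+r\theta_r\bigr)+2\Lambda r\theta_r\le4\Lambda r\theta_r\le8\Lambda\operatorname{Top}_r(L^*).$$
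For an arbitrary $r'\le\ell$, choose $r\le r'<2r$. Then
$$\operatorname{Top}_{r'}(A(T))\le2\operatorname{Top}_r(A(T))\le16\Lambda\operatorname{Top}_{r'}(L^*).$$
Claim 8 completes the proof. ∎

**Proof of Theorem 4.** Delete the clients whose weights are all zero, and define
$$f(x)=h\Bigl(\bigl(\textstyle\sum_uw_j(u)|x_u|^p\bigr)_{j\le\ell}\Bigr)^{1/p}.$$
The function $f$ is monotone, homogeneous, and positive on nonzero vectors. Its unit ball is convex because $f^p$ is convex. So $f$ is a monotone norm, and the chain rule gives its oracle from that of $h$.

For a selection instance, put $A_{vj}=\delta_v^p\sum_{u\in Q_v}w_j(u)$. The blocks are disjoint, so $f(a(T))^p=h(A(T))$. Lemma 16 is therefore a $(16\Lambda)^{1/p}$-selector for $f$. Theorem 3 approximates $f^p$ within a factor of $456^p\cdot16\Lambda$. ∎

**Remark 17.** Different groups may also measure their costs differently. Let $\varphi_{ju}$ be convex nondecreasing functions with $\varphi_{ju}(0)=0$. Suppose that we have an oracle for the norm
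$$f(x)=\inf\Bigl\{\lambda>0:\ \textstyle\sum_u\varphi_{ju}(|x_u|/\lambda)\le1\text{ for all }j\le\ell\Bigr\}.$$
Guess $\lambda\in[\mathrm{opt},2\,\mathrm{opt}]$. Apply Lemma 16 with $h=\max$ and $A_{vj}=\sum_{u\in Q_v}\varphi_{ju}(\delta_v/\lambda)$. The output satisfies $h(A(T))\le16\Lambda$, so $f(a(T))\le16\Lambda\lambda$ by convexity. Thus, we still get an $O(\log\ell/\log\log\ell)$-approximation when each group has its own weighted Orlicz norm.

### 6.2 Supermodular Norms

Here the greedy algorithm suffices. The first step of its analysis resembles the online load balancing argument of Kesselheim et al. (2024).

**Proof of Theorem 5.** Start with $T=\emptyset$. For $\lceil s/2\rceil$ steps, add the item $v\notin T$ that minimizes $f(a(T)+a_v)$. We show that this is an $O(q/\log q)$-selector.

Scale $f$ so that $\mathrm{opt}=1$, and let $T^*$ be optimal. Consider one step, and let $\phi$ and $\phi'$ be the values of $f(a(T))$ before and after it. Before the step, the set $W=T^*\setminus T$ has more than $s/2$ items, each of norm at most $1$. In particular, $\phi'\le\phi+1$.

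By supermodularity and the triangle inequality,
$$\sum_{v\in W}\bigl(f(a(T)+a_v)^q-\phi^q\bigr)\le f(a(T)+a(W))^q-\phi^q\le(\phi+1)^q-\phi^q.$$
The greedy choice is at least as good as the average item of $W$, so
$$(\phi')^q\le\phi^q+\frac2s(\phi+1)^q.$$

Let $\lambda=2q/\ln q$. If $\phi\ge\lambda$, then $(1+1/\phi)^q\le e^{q/\lambda}=\sqrt q$. In that case,
$$\phi'\le\phi\,(1+2\sqrt q/s)^{1/q}\le\phi\cdot e^{2/(s\sqrt q)}.$$
If the value ever reaches $\lambda$, it is at most $\lambda+1$ at that moment. At most $s$ further steps multiply it by at most $e^{2/\sqrt q}<5$. The final value is thus at most $5(\lambda+1)$, and Theorem 3 applies. ∎

This proof does not use the disjointness of the blocks. We can therefore run the greedy algorithm on the vectors $A_v$ from the proof of Theorem 4, with the $\ell_q$-norm for $q=\max(2,\lceil\log_2\ell\rceil)$. This gives the guarantee of Makarychev and Vakilian (2021) deterministically.

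### 6.3 Submodular and Arbitrary Norms

We use the following result of Svitkina and Fleischer (2011). Let $H$ be a nonnegative submodular function on $m\ge2$ elements, given by a value oracle. Suppose that some set of size at least $s$ has value less than a given number $B$. Then a randomized polynomial-time algorithm finds, with high probability, a set of size at least $s/2$ and value at most $5\sqrt{m/\ln m}\cdot B$.

**Proof of Theorem 6(a).** The blocks are disjoint, so $a(T\cup T')=a(T)\vee a(T')$ and $a(T\cap T')=a(T)\wedge a(T')$. Hence $H(T)=f(a(T))$ is submodular. Trying powers of two for $B$ turns the result above into an $O(\sqrt{m/\log m})$-selector. Apply Theorem 3, where $m\le2k$. ∎

**Proof of Theorem 6(b).** We construct a $4\alpha$-selector for instances with $m\le2k$ items. There are two cases.

*Case $s\ge m/\alpha$.* Use the ellipsoid method to minimize $f(\sum_vx_va_v)$, within a factor of 2, over $x\in[0,1]^m$ with $\sum_vx_v=s$. The value found is at most $2\,\mathrm{opt}$. Return $T=\{v:x_v\ge s/(2m)\}$. The other coordinates of $x$ sum to at most $s/2$, so $|T|\ge s/2$. Moreover, $a(T)\le2\alpha\sum_vx_va_v$, and hence $f(a(T))\le4\alpha\cdot\mathrm{opt}$.

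*Case $s<m/\alpha$.* Let $b=\lceil s/(2\alpha)\rceil$ and start with $T=\emptyset$. While $|T|<s/2$, find by enumeration the cheapest set of $b$ items outside $T$, and add it to $T$. In each round, at least $\lceil s/2\rceil\ge b$ items of an optimal selection are still available. So the added set has norm at most $\mathrm{opt}$. There are at most $\lceil\alpha\rceil$ rounds.

Finally, $b\le b_0:=\lceil k/\alpha^2\rceil\le2k/\alpha^2$. The number of sets examined per round is therefore at most
$$(2ek/b_0)^{b_0}\le(2e\alpha^2)^{2k/\alpha^2}=\exp(O(k\log\alpha/\alpha^2)).\qquad∎$$

## Appendix A Finding the Value of $z$

We have $z^*=0$ exactly when the clients occupy at most $k$ locations and all these locations are candidates. This can be checked directly.

Otherwise, let $d_{\min}$ and $d_{\max}$ be the smallest and largest positive distances between a client and a candidate. By monotonicity,
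$$d_{\min}\cdot\min_uf(\mathbf 1_{\{u\}})\le z^*\le d_{\max}\cdot f(\mathbf 1_P).$$
We try every power of two between the lower bound and twice the upper bound. There are polynomially many such values, and one of them lies in $[z^*,2z^*]$. We abandon a run if it exceeds the time bound of Theorem 9, and we output the cheapest solution found over all runs.

## Appendix B Lower Bound in the Oracle Model

We prove Theorem 6(c) by adapting the hard functions of Svitkina and Fleischer (2011).

Let
$$\beta=\lfloor k/(22\alpha^2)\rfloor\ge1,\qquad s=\alpha\beta+1\le2\alpha\beta,\qquad n=k+s\le2k.$$
Take $P=F$ to be $n$ points at pairwise distance $1$. For a uniformly random set $W\subseteq P$ of size $s$, define
$$H_0(T)=\min(|T|,s),\qquad H_W(T)=\min\bigl(|T\setminus W|+\min(|T\cap W|,\beta),\ s\bigr).$$
Both are rank functions of matroids without loops. Their Lovász extensions, applied to $|x|$, are monotone submodular norms $f_0$ and $f_W$.

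A solution $C$ costs $H_0(P\setminus C)=s$ under $f_0$, and $H_W(P\setminus C)$ under $f_W$. In particular, the optimum under $f_W$ is at most $H_W(W)=\beta$.

Fix a set $T$, and fix a subset $T'\subseteq T$ of size $\min(|T|,s)$. Suppose that $H_W(T)\ne H_0(T)$. Then $|T\cap W|>\beta$ and $|T\setminus W|<s-\beta$. This implies $|T'\cap W|>\beta$: by the first inequality if $T'=T$, and by the second if $|T'|=s$. Therefore,
$$\Pr_W[H_W(T)\ne H_0(T)]\le\binom s\beta\Bigl(\frac sn\Bigr)^\beta\le\Bigl(\frac{es^2}{\beta n}\Bigr)^\beta\le\Bigl(\frac{4e\alpha^2\beta}{k}\Bigr)^\beta\le2^{-\beta}.$$

The oracle for a Lovász extension sorts the coordinates of $x$ in decreasing order, with a fixed rule for ties. It evaluates the set function on the $n$ prefixes, and the successive differences form the dual vector. So each answer is determined by $n$ values of the set function.

Consider an algorithm that makes at most $N$ queries. Fix its random bits and run it on $f_0$. This run determines at most $Nn+1$ sets: those used by the oracle, and the complement of the output.

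With probability at least $1-(Nn+1)2^{-\beta}$ over $W$, the functions $H_0$ and $H_W$ agree on all of these sets. The run on $f_W$ is then identical, and its output costs $s>\alpha\beta$. Hence, an algorithm that achieves ratio $\alpha$ with probability at least $1/2$ on every instance must satisfy
$$(2kN+1)2^{-\beta}\ge1/2.$$
This is the claimed bound on $N$. If $N$ is polynomial in $k$, then $\beta=O(\log k)$, and so $\alpha=\Omega(\sqrt{k/\log k})$. ∎
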